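\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{zahl}{Zahl's theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\PS}{\mathrm{PS}}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\title[Waring's problem for almost every exponent]{Waring's problem and linear equations in Piatetski-Shapiro sequences for almost every exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\PS(\al)=\{\fl{n^\al}:n\in\N\}$. We prove that, for Lebesgue-almost every $\al>1$, almost all positive integers are sums of $\ce\al$ elements of $\PS(\al)$, with the expected number of representations. This number of summands is the least possible. For the same $\al$, every large integer is a sum of $2\ce\al$ elements, and every linear equation in at least $2\ce\al$ variables is solvable in $\PS(\al)$ unless signs or divisibility forbid it. With one more variable, the theorems of Rado and Roth hold in $\PS(\al)$. The integers $n$ may be taken prime. The proof regards each tuple $(n_i)$ as a plane curve parametrised by the exponent and applies a Kakeya-type estimate of Zahl.
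\end{abstract}

\maketitle

\section{Introduction}

Glasscock \cite{Gl} asked which linear equations have infinitely many solutions in $\PS(\al)$. For a class of equations $y=ax+b$ he showed that, for almost every $\al$, the answer changes at $\al=2$. He asked for the corresponding thresholds for $x+y=z$ and for more general equations. The sequence has about $X^{1/\al}$ terms up to $X$, so the natural guess for an equation in $s$ variables is $\al=s$.

We prove that this guess is correct for $x_1+\dots+x_s=M$ and almost all $M$. We also prove that every individual equation without an obvious obstruction is solvable for almost every $\al<\fl{s/2}$.

\subsection{Previous results}
For $\al<2$, the progressions found by Frantzikinakis and Wierdl \cite{FW} solve $x+y=z$ and the translation-invariant equations. Chapman, Chow and Holdridge \cite{CCH} proved the theorems of Rado and Roth in $\PS(\al)$ for $\al<2$ and $s\ge5$, and in shorter ranges for $s=3,4$. Matsusaka and Saito \cite{MS} solved $ax+by=cz$ for a set of $\al>2$ of positive Hausdorff dimension. In the other direction, Saito \cite{Sa} showed that $x_1+\dots+x_{s-1}=x_s$ has only finitely many solutions for almost every $\al>s$.

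For larger $\al$, the positive results come from Waring's problem with non-integral exponent,
\begin{equation}\label{waring}
\fl{n_1^\al}+\dots+\fl{n_s^\al}=M,
\end{equation}
which goes back to Segal in the 1930s. The asymptotic formula was proved with $O(\al^3\log\al)$ variables by Deshouillers \cite{De} and with $O(\al^2\log\al)$ by Arkhipov and Zhitkov \cite{AZ}. Work of Poulias \cite{Po}, Madritsch \cite{Ma} and T\'afula \cite{Ta} gives it for $s>(\fl{2\al}+1)(\fl{2\al}+2)$. The underlying mean value estimate is refined in \cite{Bh}. For $\al<3/2$ two summands suffice \cite{Ko}.

Let $H(\al)$ be the least $s$ such that, for each $\eps>0$ and all large real $M$, the inequality $|p_1^\al+\dots+p_s^\al-M|<\eps$ has a solution in primes. Piatetski-Shapiro \cite{PS} proved in 1952 that $H(\al)\le(4+o(1))\al\log\al$, and Kumchev and Petrov \cite{KP} improved the lower order terms. Six primes for all large $M$, and three for almost all $M$, are shown in \cite{ZLZ} to suffice for non-integral $\al$ up to about $2.12$.

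All the bounds I know for large non-integral $\al$, whether for every or for almost every $\al$, need at least a constant times $\al\log\al$ variables. For integer exponents, Chow and Dietmann \cite{CD} have very recently proved $G(k)=O(k)$. See also Davidson \cite{Da}, where $G(7)\le30$ and $G(8)\le38$. As far as I know, the statement that $k+1$ powers represent almost all locally admissible integers is open for every $k\ge4$.

\subsection{New results}
Throughout, $w$ is either of two weights on $\N$: the constant $1$, or the function equal to $\log n$ on primes and $0$ elsewhere. For vectors we put $w(n)=\prod_iw(n_i)$ and $n^t=(n_1^t,\dots,n_m^t)$, and we take integer parts coordinatewise. Let $\mathcal R_s(M)$ be the sum of $w(n)$ over the solutions of \eqref{waring}, and put
\[
\mathcal J_s(M)=\frac{\Gamma(1+1/\al)^s}{\Gamma(s/\al)}\,M^{s/\al-1}.
\]
``Almost all integers'' means all outside a set of natural density zero. In the four theorems below, $\al$ lies in a single set of non-integers of full measure in $(1,\infty)$.

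\begin{theorem}\label{T1}
For almost every $\al>1$ the following hold for both weights.
\begin{enumerate}
\item[(i)] If $s>\al$, then
\[
\sum_{M\le X}|\mathcal R_s(M)-\mathcal J_s(M)|=o(X^{s/\al}).
\]
In particular, almost all positive integers are sums of $\ce\al$ numbers $\fl{p^\al}$ with $p$ prime.
\item[(ii)] If $s\ge2\ce\al$, then $\mathcal R_s(M)\ge(1-o(1))\mathcal J_s(M)$ as $M\to\infty$. In particular, every large integer is a sum of $2\ce\al$ numbers $\fl{p^\al}$.
\item[(iii)] $H(\al)\le2\ce\al$.
\end{enumerate}
\end{theorem}

Part (i) is best possible: if $s<\al$, then only $O(X^{s/\al})=o(X)$ integers up to $X$ have the form \eqref{waring}. Part (ii) is within one variable of the range $s>2\al$ that square-root cancellation would give in the circle method. For example, for almost every $\al\in(7,8)$, eight summands suffice for almost all integers and sixteen for all large integers.

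\begin{theorem}\label{T2}
For almost every $\al>1$ the following hold for all $s$ and all $a\in(\Z\setminus\{0\})^s$.
\begin{enumerate}
\item[(i)] If $s>\al$, $\gcd(a)=1$ and some $a_i$ is positive, then $a\cdot x=M$ has a solution $x\in\PS(\al)^s$ for almost all $M\in\N$.
\item[(ii)] If $s\ge2\ce\al$, the $a_i$ are not all of the same sign, and $b$ is a multiple of $\gcd(a)$, then for large $X$ the equation $a\cdot x=b$ has $\gg X^{s/\al-1}$ solutions in pairwise distinct $x_i\in\PS(\al)\cap[1,X]$.
\end{enumerate}
\end{theorem}

Together with \cite{Sa}, this places the transition for $x_1+\dots+x_{s-1}=x_s$ between $\fl{s/2}$ and $s$.

\begin{theorem}\label{T3}
For almost every $\al>1$ the following hold for all $s\ge2\ce\al+1$ and all $a\in(\Z\setminus\{0\})^s$.
\begin{enumerate}
\item[(i)] If some non-empty subfamily of the $a_i$ sums to zero, then every finite colouring of $\PS(\al)$ has a monochromatic solution of $a\cdot x=0$ with pairwise distinct entries.
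\item[(ii)] If $\sum a_i=0$, then every subset of $\PS(\al)$ of positive relative upper density contains a solution of $a\cdot x=0$ with pairwise distinct entries.
\end{enumerate}
\end{theorem}

The condition in (i) is necessary, by Rado's theorem. All three theorems follow from a local limit theorem in total variation. For $a\in(\Z\setminus\{0\})^m$, $K\in\N$ and a function $W$ on $(0,\infty)^m$, put
\[
D(\al,N;W)=\sum_{M\in\Z}\Bigg|\sum_{\substack{n\in\N^m\\ a\cdot\fl{Kn^\al}=M}}w(n)W(n/N)-\int_{a\cdot\fl{Ky^\al}=M}W(y/N)\,dy\Bigg| .
\]

\begin{theorem}\label{T4}
For almost every $\al>1$ the following holds. For all $m>\al$, all $a$, $K$ and $w$, and every bounded Riemann integrable $W$ of bounded support,
\[
D(\al,N;W)=o(N^m)\qquad(N\to\infty).
\]
\end{theorem}

These results are metric and identify no particular $\al$. They do not decide $x+y=z$ for $2<\al<3$, nor Bergelson's questions on IP structure recorded in \cite{Gl}.

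\subsection{The method}
To each $n$ of size $N$ we attach the graph of $t\mapsto\sum a_i(n_i/N)^t$. There are about $N^m$ such curves, and we must understand them at resolution $N^{-\al}$. When $m>\al$, a theorem of Zahl \cite{Za} shows that their density is bounded, in an $L^p$ sense, up to a factor $N^\eps$. The link between such estimates and one-parameter families of projections is due to K\"aenm\"aki, Orponen and Venieri \cite{KOV}; see also \cite{GGW}.

An upper bound with an $N^\eps$ loss does not give equidistribution, and it says nothing about integer parts. We deal with both problems by following the point $n^t$ on the cylinder $\R^m/\{\lambda\in\Z^m:a\cdot\lambda=0\}$. Over short time intervals it moves along a straight line, and averaging along lines in many directions smooths any test function by a power of $N$. This gain beats the loss. Combining a Kakeya-type bound with high-frequency decay is a device familiar from Bourgain's circular maximal theorem (see \cite[\S1.3]{Za}). Theorem \ref{T3} uses a one-sided version of Green's transference principle \cite{Gr}.

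We write $e(x)=e^{2\pi ix}$.

\section{The family of curves}\label{S2}

Fix $m\ge2$ and $a\in(\Z\setminus\{0\})^m$ with $\gcd(a)=1$. Let $I\subset(1,m)$ be a compact interval and $Q=J_1\times\dots\times J_m\subset(0,\infty)^m$ a closed cube. We call $(I,Q)$ \emph{admissible} if the intervals $J_i$ are pairwise disjoint and
\begin{equation}\label{adm}
a_iu_i^t+a_ju_j^t\ne0\qquad(i\ne j,\ u\in Q,\ t\in I).
\end{equation}
Fix an admissible pair. Until the end of the proof of Proposition \ref{P2}, implied constants may depend on $a,I,Q,K$ and $\eps$, and $N$ is large. Put
\[
F_u(t)=a\cdot u^t,\qquad p=\frac m{m-1}.
\]

We use the following result \cite[Theorem 1.11]{Za}.

\begin{zahl}
Let $k\ge1$, let $I$ be a compact interval, and let $\mathcal F\subset C^\infty(I)$. Suppose that $\sup_{f\in\mathcal F}\|f^{(j)}\|_\infty<\infty$ for each $j\ge0$, and that for some $c>0$
\[
\inf_{t\in I}\sum_{j=0}^k|f^{(j)}(t)-g^{(j)}(t)|\ge c\|f-g\|_{C^k(I)}\qquad(f,g\in\mathcal F).
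\]
Let $\eps>0$ and let $\delta>0$ be sufficiently small. If $\mathcal G\subset\mathcal F$ has at most $r/\delta$ elements in every ball of $C^k(I)$ of radius $r\ge\delta$, then
\[
\Big\|\sum_{f\in\mathcal G}1_{f^\delta}\Big\|_{(k+1)/k}\le\delta^{-\eps}(\delta\,\#\mathcal G)^{k/(k+1)},
\]
where $f^\delta$ is the $\delta$-neighbourhood of the graph of $f$.
\end{zahl}

The next lemma shows that this applies to $\mathcal F=\{F_u:u\in Q\}$ with $k=m-1$.

\begin{lemma}\label{L1}
For $u,v\in Q$ and $t\in I$,
\[
\sum_{j=0}^{m-1}|F_u^{(j)}(t)-F_v^{(j)}(t)|\asymp|u-v|.
\]
\end{lemma}

\begin{proof}
The upper bound is the mean value theorem. For the lower bound put $b_i=\log u_i-\log v_i$ and $z_i(\sigma)=\log v_i+\sigma b_i$, and let $f(t)=(F_u(t)-F_v(t))/t$. Then
\[
f^{(j)}(t)=\sum_{i=1}^mA_{ji}\,a_ib_i,\qquad A_{ji}=\int_0^1z_i(\sigma)^je^{tz_i(\sigma)}\,d\sigma\qquad(0\le j<m).
\]
By multilinearity and Vandermonde's formula,
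\[
\det A=\int_{[0,1]^m}\prod_ie^{tz_i(\sigma_i)}\prod_{i<l}\big(z_l(\sigma_l)-z_i(\sigma_i)\big)\,d\sigma .
\]
The $z_i$ lie in the disjoint compact intervals $\log J_i$. So the integrand has constant sign and is bounded away from zero, and $A^{-1}$ is bounded. Hence $\sum_{j<m}|f^{(j)}(t)|\gg|u-v|$, and Leibniz's rule finishes the proof.
\end{proof}

\begin{lemma}\label{L2}
Let $\eps>0$, let $B\subset Q$ be a cube of side $\rho$, and let $\delta$ be sufficiently small with $\rho^{1-m}N^{-m}\le\delta\le\rho$. Put
\[
h_B(t,y)=\frac{\#\{n\in\Z^m\cap NB:\ |F_{n/N}(t)-y|\le\delta\}}{N^m\rho^{m-1}\delta}.
\]
Then $\|h_B\|_{L^p(I\times\R)}\ll\delta^{-\eps}\rho^{1/p}$.
\end{lemma}

\begin{proof}
Let $E=N^m\rho^{m-1}\delta\ge1$ and $q=\ce{CE^{1/m}}$, where $C$ is a large constant. Split $\Z^m\cap NB$ into $q^m\ll E$ residue classes modulo $q$. Let $\mathcal G$ consist of the $F_{n/N}$ with $n$ in one class.

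Suppose that a ball of radius $r$ in $C^{m-1}(I)$ contains at least two members of $\mathcal G$. The corresponding points $n/N$ lie in a translate of $(q/N)\Z^m$. By Lemma \ref{L1} they form a set of diameter $O(\min(r,\rho))$, and this diameter is at least $q/N$. Their number is therefore
\[
\ll\big(\min(r,\rho)N/q\big)^m\le r\rho^{m-1}N^mq^{-m}\le C^{-m}r/\delta .
\]
So $\mathcal G$ satisfies the hypothesis of Zahl's theorem if $C$ is large. The same count gives $\#\mathcal G\ll\rho/\delta$. Thus each class contributes $O(\delta^{-\eps}\rho^{1/p})$ to $\|Eh_B\|_p$. Sum over the classes.
\end{proof}

The next lemma will show that the velocities $\frac d{dt}n^t$ are well spread, even when $a\cdot n^t$ is approximately prescribed.

\begin{lemma}\label{L3}
Let $t\in I$, $y\in\R$ and $\rho>0$. Put
\[
Z=\{u^t:\ u\in Q,\ |F_u(t)-y|\le\rho\},\qquad V(z)=\big(z_i\log(N^tz_i)\big)_{i=1}^m .
\]
Then $\big|\int_Ze(\xi\cdot V(z))\,dz\big|\ll\rho\,|\xi|^{-1/3}$ for all non-zero $\xi\in\R^m$.
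\end{lemma}

\begin{proof}
The set $Z$ is the intersection of a bounded box with the slab $|a\cdot z-y|\le\rho$. It has measure $O(\rho)$, so we may assume $|\xi|\ge1$.

Choose $i$ with $|\xi_i|\gg|\xi|$ and any $j\ne i$. Slice $Z$ by the lines $\sigma\mapsto z+\sigma(a_j\mathbf e_i-a_i\mathbf e_j)$. The form $a\cdot z$ is constant on each line. So the lines meeting $Z$ form a set of $(m-1)$-dimensional measure $O(\rho)$, and each meets $Z$ in a segment of bounded length. On such a segment the phase $f(\sigma)=\xi\cdot V$ satisfies
\[
f''=\frac{a_j^2}{z_i}\xi_i+\frac{a_i^2}{z_j}\xi_j,\qquad
f'''=-\frac{a_j^3}{z_i^2}\xi_i+\frac{a_i^3}{z_j^2}\xi_j .
\]
The determinant of this system is $a_i^2a_j^2(a_iz_i+a_jz_j)/(z_iz_j)^2$, which is bounded away from zero by \eqref{adm}. Hence $|f''|+|f'''|\gg|\xi|$.

Also $f''',f''''\ll|\xi|$. So the segment splits into $O(1)$ pieces, on each of which one of $|f''|,|f'''|$ is $\gg|\xi|$ throughout. Van der Corput's lemma \cite[Ch.~VIII, \S1.2]{St} states that $|\int e(f)|\ll_k\lambda^{-1/k}$ over any interval on which $|f^{(k)}|\ge\lambda$, for $k\ge2$. Each segment therefore contributes $O(|\xi|^{-1/3})$.
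\end{proof}

\section{Cancellation at one scale}\label{S3}

Let $\Lambda=\{\lambda\in\Z^m:a\cdot\lambda=0\}$. Fix a smooth even probability density $\varphi$ supported in the unit ball of $\R^m$, and write $\varphi_r(x)=r^{-m}\varphi(x/r)$. Set
\[
\eta=\min\Big(\frac1{20},\frac{m-\max I}{3m}\Big),\qquad L=N^\eta,\qquad r_0=L^{-1/(6m)} .
\]

\begin{proposition}\label{P1}
Let $I'\subset I$ be an interval of length at most $1/\log N$, and put $X=N^{\inf I'}$. Let $\Phi:\R\times\R^m\to[-1,1]$ be a Borel function such that $\Phi(t,x)$ is $\Lambda$-periodic in $x$ and vanishes for $t\notin I'$. Let $r_0\le r\le XN^{-1/4}$, and put $\Psi=\Phi*(\varphi_r-\varphi_{2r})$, with the convolution taken in $x$. Then
\[
\sum_{n\in\Z^m\cap NQ}\Big|\int\Psi(t,n^t)\,dt\Big|\ll N^mL^{-1/(7m+7)} .
\]
\end{proposition}

\begin{proof}
We have $N^t\asymp X$ on $I'$ and $r/X\le L^{-5}$. The function $\Psi$ is bounded by $2$. In $x$ it is $\Lambda$-periodic and $O(1/r)$-Lipschitz.

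\medskip\noindent\emph{Step 1: straightening the trajectories.}
Put $\tau=Lr/X\le L^{-4}$ and
\[
T_t(x,v)=\int_0^1\Psi(t+\theta\tau,x+\theta v)\,d\theta,\qquad
v_t(u)=\tau\big((Nu_i)^t\log(Nu_i)\big)_{i=1}^m .
\]
For $t\in I'$ and $0\le\theta\le1$, Taylor's theorem gives
\[
n^{t+\theta\tau}=n^t+\theta v_t(n/N)+O(\tau^2X\log^2N),
\]
and the error is $O(r/L)$. In $\int\Psi(t,n^t)\,dt$, replace $t$ by $t+\theta\tau$ and average over $\theta$. The values $t\notin I'$ contribute $O(\tau)$. Therefore
\begin{equation}\label{straight}
\int\Psi(t,n^t)\,dt=\int_{I'}T_t\big(n^t,v_t(n/N)\big)\,dt+O(1/L).
\end{equation}

\medskip\noindent\emph{Step 2: from integer points to Lebesgue measure.}
For $t\in I'$, $y\in\R$ and $u\in Q$ define
\[
U_t(y,u)=\sup\{|T_t(x,v_t(u))|:\ a\cdot x=N^ty\}\le2 .
\]
The function $T_t$ is $O(1/r)$-Lipschitz in $(x,v)$. On $Q$, both $|v_t|$ and the Lipschitz constant of $v_t$ are $O(Lr\log N)$. Hence $U$ is measurable and
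\begin{equation}\label{lip}
|U_t(y,u)-U_t(y',u')|\ll\frac Xr|y-y'|+L(\log N)|u-u'| .
\end{equation}

Partition $Q$ into congruent cubes $B$ of side $\rho\in[L^{-3},2L^{-3}]$, and put $\delta=r/(LX)$. Then $\delta\le L^{-6}\le\rho$. By the choice of $\eta$,
\[
\delta\ge L^{-2}N^{-\max I}\ge L^{3m-3}N^{-m}\ge\rho^{1-m}N^{-m}.
\]
This is where $m>\max I$ is needed. Lemma \ref{L2} now applies to each $B$.

Suppose that $n/N$ and $u$ lie in $B$ and that $|y-F_{n/N}(t)|\le\delta$. Since $a\cdot n^t=N^tF_{n/N}(t)$, inequality \eqref{lip} gives
\[
|T_t(n^t,v_t(n/N))|\le U_t(F_{n/N}(t),n/N)\le U_t(y,u)+O(1/L).
\]
Average this over all such $(y,u)$, which form a set of measure $2\delta\rho^m$. Insert the result in \eqref{straight} and sum over $n$. We obtain
\begin{equation}\label{avg}
\frac1{N^m}\sum_n\Big|\int\Psi(t,n^t)\,dt\Big|
\ll\frac1L+\frac1\rho\sum_B\int_{I'}\int_B\int_\R h_B(t,y)U_t(y,u)\,dy\,du\,dt .
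\end{equation}

The integrand vanishes unless $|y-F_u(t)|\le C_0\rho$, for a constant $C_0$. Let $\mu$ be the measure $\rho^{-1}dy\,du\,dt$ restricted to that region of $\R\times Q\times I'$. Its total mass is $O(1)$. Write $h(y,u,t)=h_B(t,y)$ for $u\in B$. By Lemma \ref{L2},
\[
\int h^p\,d\mu\ll\rho^{-1}\sum_B\rho^m\cdot\delta^{-\eps p}\rho\ll\delta^{-\eps p}.
\]
The exponent conjugate to $p$ is $m$. So by H\"older's inequality the last term of \eqref{avg} is
\[
\ll\delta^{-\eps}\|U\|_{L^m(\mu)}\ll N^{m\eps}\|U\|_{L^{m+1}(\mu)}.
\]
As $\eps$ is arbitrary, it suffices to prove, uniformly for $t\in I'$, that
\begin{equation}\label{goal}
\int_Q\int_{|y-F_u(t)|\le C_0\rho}U_t(y,u)^{m+1}\,dy\,du\ll\rho L^{-1/6}.
\end{equation}

\medskip\noindent\emph{Step 3: removing the supremum.}
Fix $t\in I'$ and let $\mathcal C=\R^m/\Lambda$. Since $\gcd(a)=1$, an integral unimodular change of variables identifies $\mathcal C$ with $\R\times(\R/\Z)^{m-1}$, the first coordinate being $a\cdot x$.

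Suppose $U_t(y,u)=b>0$. By the Lipschitz bound, $|T_t(\cdot,v_t(u))|\ge b/2$ on a ball of radius $\gg br_0$ in the torus $\{a\cdot x=N^ty\}\subset\mathcal C$. As $br_0\le2$, this ball has measure $\gg(br_0)^{m-1}$. Since $r_0^{1-m}\le L^{1/6}$, it follows that
\begin{equation}\label{fibre}
U_t(y,u)^{m+1}\ll L^{1/6}\int_{\{a\cdot x=N^ty\}}|T_t(x,v_t(u))|^2\,dx,
\end{equation}
where the integral is with respect to Haar measure on that torus.

Cover the values of $y$ occurring in \eqref{goal} by $O(1/\rho)$ intervals of length $\rho$. Let $Y$ be one of them, with centre $y_0$. We must show that it contributes $O(\rho^2L^{-1/6})$. For $y\in Y$, the relevant $u$ satisfy $|F_u(t)-y_0|\le(C_0+1)\rho$. Let $Z$ be the set of the corresponding points $z=u^t$. Then $du\asymp dz$, and in the notation of Lemma \ref{L3},
\[
v_t(u)=\kappa V(z),\qquad\kappa=\tau N^t/t\asymp Lr .
\]

Let $f_\theta(x)=\Phi(t+\theta\tau,x)$ if $|a\cdot x-N^ty_0|\le\rho N^t$, and $f_\theta(x)=0$ otherwise. This is a function on $\mathcal C$ with $\|f_\theta\|_{L^2(\mathcal C)}^2\ll\rho X$. The value $T_t(x,v_t(u))$ involves $\Phi$ only at spatial points within $O(Lr\log N)=o(\rho X)$ of $x$. So when $a\cdot x\in N^tY$, it is unchanged if we replace $\Phi(t+\theta\tau,\cdot)$ by $f_\theta$.

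Write $\psi=\varphi_r-\varphi_{2r}$. By \eqref{fibre} and $dy=N^{-t}d(a\cdot x)$, the contribution of $Y$ is $O(L^{1/6}X^{-1}\mathcal I)$, where
\[
\mathcal I=\int_Z\Big\|\int_0^1(f_\theta*\psi)\big(\cdot+\theta\kappa V(z)\big)\,d\theta\Big\|_{L^2(\mathcal C)}^2dz .
\]

\medskip\noindent\emph{Step 4: orthogonality.}
The characters of $\mathcal C$ are the functions $e(\xi\cdot x)$ with $\xi\in\R a+\Z^m$. By Plancherel's theorem on $\mathcal C$,
\[
\mathcal I=\int_0^1\!\!\int_0^1\!\!\int\widehat{f_\theta}(\xi)\overline{\widehat{f_{\theta'}}(\xi)}\,
\Big[|\widehat\psi(\xi)|^2\int_Ze\big((\theta-\theta')\kappa\,\xi\cdot V(z)\big)\,dz\Big]d\xi\,d\theta\,d\theta'.
\]
Since $\int\psi=0$, we have $|\widehat\psi(\xi)|^2\ll\min(1,r|\xi|)^2\le(r|\xi|)^{1/3}$. By Lemma \ref{L3}, the expression in square brackets is therefore
\[
\ll\rho\,(L|\theta-\theta'|)^{-1/3},
\]
uniformly in $\xi$. Cauchy--Schwarz in $\xi$ now gives $\mathcal I\ll\rho X\cdot\rho L^{-1/3}$. So $Y$ contributes $O(\rho^2L^{-1/6})$, and \eqref{goal} follows.
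\end{proof}

\section{Proof of Theorem \ref{T4}}

\begin{proposition}\label{P2}
Let $(I,Q)$ be admissible, and fix $K$ and $w$. For almost every $\al\in I$ we have $D(\al,N;1_Q)=o(N^m)$ as $N\to\infty$ through powers of $2$.
\end{proposition}

\begin{proof}
Let $\chi_M$ be the indicator function of $\{x\in\R^m:a\cdot\fl{Kx}=M\}$. These functions are $\Lambda$-periodic and sum to $1$.

Partition $I$ into $O(\log N)$ intervals $I'$ of length at most $1/\log N$. For each one, let $X$ be as in Proposition \ref{P1}, and let $r_1$ be the number of the form $2^jr_0$ in $(XN^{-1/4},2XN^{-1/4}]$. For $t\in I'$ put
\[
E_N(t)=\sum_M\Big|\sum_{n\in\Z^m\cap NQ}w(n)\,(\chi_M-\chi_M*\varphi_{r_1})(n^t)\Big| .
\]

\emph{Fine scales.} Let $g(t,M)$ be the sign of the inner sum, and put $\Phi(t,x)=1_{I'}(t)\sum_Mg(t,M)\chi_M(x)$. Then
\[
\int_{I'}E_N(t)\,dt=\sum_nw(n)\int(\Phi-\Phi*\varphi_{r_1})(t,n^t)\,dt .
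\]
Decompose
\[
\Phi-\Phi*\varphi_{r_1}=(\Phi-\Phi*\varphi_{r_0})+\sum_{r=r_0,2r_0,\dots,r_1/2}\Phi*(\varphi_r-\varphi_{2r}).
\]
Proposition \ref{P1} applies to each of the $O(\log N)$ terms of the sum. The first term vanishes at $(t,n^t)$ unless some $n_i^t$ is within $r_0$ of $K^{-1}\Z$. As $t$ runs over $I'$, the number $n_i^t$ increases with speed $\gg X$ through an interval of length $O(X)$. So these $t$ have measure $O(r_0)$.

Since $w(n)\ll(\log N)^m$, we conclude that $\int_IE_N(t)\,dt\ll N^{m-c}$ for some $c>0$. Thus $\sum_j2^{-jm}E_{2^j}$ is integrable on $I$. For almost every $\al\in I$, therefore, $E_N(\al)=o(N^m)$ along powers of $2$.

\emph{Coarse scales.} Fix such an $\al$, and note that $r_1\asymp N^{\al-1/4}$. By the triangle inequality, and by choosing signs as above, it remains to show that
\begin{equation}\label{coarse}
\sum_{n\in\Z^m\cap NQ}w(n)(G*\varphi_{r_1})(n^\al)=\int_{NQ}G(y^\al)\,dy+o(N^m),
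\end{equation}
uniformly over Borel functions $G:\R^m\to[-1,1]$.

The function $y\mapsto(G*\varphi_{r_1})(y^\al)$ is $O(N^{-3/4})$-Lipschitz on $NQ$. Cut $NQ$ into cubes of side $\asymp N^{2/3}$. On each cube this function varies by $o(1)$, and the sum of $w$ is asymptotic to the volume. For the prime weight we use here Huxley's theorem \cite{Hu}, which gives $\sum_{x<n\le x+y}w(n)\sim y$ uniformly for $x^{3/5}\le y\le x$. So the left side of \eqref{coarse} equals $\int_{NQ}(G*\varphi_{r_1})(y^\al)\,dy+o(N^m)$.

Finally, let $\omega\in L^1(\R^m)$ be the density of the image of Lebesgue measure on $Q$ under $u\mapsto u^\al$. Then
\[
\Big|\int_{NQ}(G*\varphi_{r_1}-G)(y^\al)\,dy\Big|\le N^m\|\omega*\varphi_{r_1/N^\al}-\omega\|_1=o(N^m),
\]
because $r_1/N^\al\to0$. This proves \eqref{coarse}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
Dividing $a$ by its greatest common divisor does not change $D$, so assume $\gcd(a)=1$. Discard the integers, and the null sets of Proposition \ref{P2} for all $m,a,K,w$ and all admissible $(I,Q)$ with rational endpoints. Let $\al$ be any remaining exponent, and let $m>\al$.

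Given $N$, write $N=\lambda N'$, where $N'$ is a power of $2$ and $1\le\lambda<2$. Then $D(\al,N;W)=D(\al,N';W_\lambda)$ with $W_\lambda(u)=W(u/\lambda)$. Let $\mathcal Z\subset[0,\infty)^m$ be the closed null set on which $u_i=0$, or $u_i=u_j$, or $a_iu_i^\al+a_ju_j^\al=0$, for some $i\ne j$.

Cover the supports of all the $W_\lambda$ by finitely many closed cubes of the grid of mesh $1/k$, inside a bounded region independent of $k$. Call a cube $Q$ good if it misses $\mathcal Z$. For a good cube, $(I,Q)$ is admissible for some rational interval $I$ containing $\al$. Hence $D(\al,N';1_Q)=o(N^m)$.

Approximate $W_\lambda$ by one of its values on each good cube, and by $0$ on the other cubes. Off the faces of the cubes, the error is bounded by a step function on the grid. The integral of this step function is at most some $\eps_k$ independent of $\lambda$, and $\eps_k\to0$ as $k\to\infty$. This holds because $W$ is Riemann integrable and bounded parts of $\mathcal Z$ have Jordan content zero.

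Now $D$ is subadditive in $W$, and the faces carry $O_k(N^{m-1})$ integer points after dilation by $N'$. Using the prime number theorem for the prime weight, we get $\limsup N'^{-m}D(\al,N;W)\le2\eps_k$. Let $k\to\infty$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

From now on $\al$ is a fixed exponent as in Theorem \ref{T4}. Implied constants may depend on $\al$ and on the equation.

\begin{proof}[Proof of Theorem \ref{T1}]
(i) Let $X\in\N$. Apply Theorem \ref{T4} with $m=s$, $a=(1,\dots,1)$, $K=1$, $N=(X+1)^{1/\al}$ and $W=1_{(0,1)^s}$. For $M\le X$ the cut-off $W$ has no effect. The sum is then $\mathcal R_s(M)$. The integral is the value at $M$ of the $s$-fold convolution of the sequence
\[
(x+1)^{1/\al}-x^{1/\al}\sim\Gamma(1+1/\al)\frac{x^{1/\al-1}}{\Gamma(1/\al)}\qquad(x=0,1,2,\dots).
\]
By the beta integral, the convolution of sequences asymptotic to $x^{\beta-1}/\Gamma(\beta)$ and $x^{\beta'-1}/\Gamma(\beta')$ is asymptotic to $x^{\beta+\beta'-1}/\Gamma(\beta+\beta')$, for $\beta,\beta'>0$. So the integral is $(1+o(1))\mathcal J_s(M)$, and the estimate in (i) follows.

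Applying it on dyadic ranges, we see that for each $\eps>0$,
\begin{equation}\label{aa}
\mathcal R_s(M)\ge(1-\eps)\mathcal J_s(M)\quad\text{for almost all }M.
\end{equation}

(ii) Write $s=s_1+s_2$ with $s_1,s_2>\al$. In the identity
\[
\mathcal R_s(M)=\sum_{M'}\mathcal R_{s_1}(M')\mathcal R_{s_2}(M-M'),
\]
keep only the terms with $\eps M\le M'\le(1-\eps)M$. For all but $o(M)$ of them, \eqref{aa} applies to both factors. Hence
\[
\mathcal R_s(M)\ge(1-\eps)^2\sum_{\eps M\le M'\le(1-\eps)M}\mathcal J_{s_1}(M')\mathcal J_{s_2}(M-M')-o(M^{s/\al-1}).
\]
Let $M\to\infty$ and then $\eps\to0$, and use the beta integral again.

(iii) For general $K$, the integral in (i) is simply multiplied by $K^{-s/\al}$. So the same argument shows that, with $s=2\ce\al$, every large integer has the form $\sum_{i\le s}\fl{Kp_i^\al}$. For large real $M$, represent $\fl{KM}$ in this way. Then $|\sum p_i^\al-M|\le s/K$, and $K$ is arbitrary.
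\end{proof}

Define $\nu(x)=\al n^{\al-1}w(n)$ if $x=\fl{n^\al}$, and $\nu(x)=0$ if $x\notin\PS(\al)$. Let $m>\al$ and $a\in(\Z\setminus\{0\})^m$, and let $P\subset(0,1]^m$ be a box. Then
\begin{equation}\label{nu}
\sum_{M\in\Z}\Big|\sum_{\substack{x\in\Z^m\cap XP\\a\cdot x=M}}\big(\nu(x_1)\cdots\nu(x_m)-1\big)\Big|=o(X^m).
\end{equation}
To see this, apply Theorem \ref{T4} with $K=1$, $N=X^{1/\al}$ and $W(u)=1_P(u^\al)\prod\al u_i^{\al-1}$, and multiply by $N^{m(\al-1)}$. In the integral, substitute $x=y^\al$. Replacing the condition $x\in XP$ by $\fl x\in XP$ costs $O(X^{m-1/\al}\log X)$ in total, in both the sum and the integral.

\begin{proof}[Proof of Theorem \ref{T2}]
We first note a consequence of \eqref{nu}. Let $P$ be a cube with centre $z$, and let $M$ be a multiple of $\gcd(a)$. The integer solutions of $a\cdot x=M$ form a coset of a fixed lattice of rank $m-1$. So there is $\gamma>0$ such that $XP$ contains $\gg X^{m-1}$ of them whenever $|M-Xa\cdot z|\le\gamma X$ and $X$ is large. By \eqref{nu}, for all but $o(X)$ of these $M$,
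\begin{equation}\label{local}
\sum_{\substack{x\in\Z^m\cap XP\\a\cdot x=M}}\nu(x_1)\cdots\nu(x_m)\gg X^{m-1}.
\end{equation}

(i) Take $m=s$ and $z\in(0,1)^s$ with $a\cdot z>0$. All but $o(X)$ of the integers within $\gamma X$ of $Xa\cdot z$ are represented. As this holds for all $X\to\infty$, almost all $M\in\N$ are represented.

(ii) The coefficients have both signs and $s\ge4$. So we can choose $z\in(0,1)^s$ with distinct coordinates and $a\cdot z=0$. Take a small cube about $z$ whose sides are pairwise disjoint. Split the variables into two blocks of sizes greater than $\al$, and write $a=(a',a'')$ and $z=(z',z'')$.

We have $a'\cdot z'=-a''\cdot z''$, and $\gcd(a)$ divides $b$. Hence there are $\gg X$ multiples $M$ of $\gcd(a')$ such that $b-M$ is a multiple of $\gcd(a'')$, and $M$ and $b-M$ lie in the windows for the first and second block respectively. For all but $o(X)$ of these $M$, \eqref{local} holds for both blocks.

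The solutions of $a\cdot x=b$ in the dilated cube therefore have total $\nu$-weight $\gg X^{s-1}$, and their entries are distinct. For $w=1$ each solution has weight $O(X^{s-s/\al})$, which gives the stated count.
\end{proof}

\section{Proof of Theorem \ref{T3}}

Write $[X]=\{1,\dots,X\}$. We use two theorems of Frankl, Graham and R\"odl \cite{FGR}, valid for $s\ge3$ and large $X$. Under the hypothesis of (i), every $k$-colouring of $[X]$ has $\gg_{a,k}X^{s-1}$ monochromatic solutions of $a\cdot x=0$. Under the hypothesis of (ii), every subset of $[X]$ with at least $\gamma X$ elements contains $\gg_{a,\gamma}X^{s-1}$ solutions.

Choose a prime $q$ with $\|a\|_1X<q\le2\|a\|_1X$. Regard $[X]$ as a subset of $\Z/q\Z$, and restrict $\nu$ to $[X]$. For $x\in[X]^s$, the equation holds modulo $q$ only if it holds in $\Z$. Convolutions and Fourier transforms on $\Z/q\Z$ are defined using the average $\E$. Put
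\[
\mathcal T(f_1,\dots,f_s)=q^{1-s}\sum_{a\cdot x=0}\prod_if_i(x_i)=\sum_\xi\prod_i\widehat{f_i}(a_i\xi).
\]

\subsection*{Two consequences of \eqref{nu}}
Let $m>\al$, fix $a'\in(\Z\setminus\{0\})^m$, and let $0\le f_1,\dots,f_m\le\nu$. Define
\begin{equation}\label{trunc}
F(y)=q^{1-m}\sum_{a'\cdot x=y}\prod_if_i(x_i),\qquad F^\flat=\min(F,1).
\end{equation}
Replacing each $f_i$ by $\nu$ can only increase $F$. Replacing each by $1_{[X]}$ gives a function bounded by $1$. So \eqref{nu} gives $\E(F-F^\flat)=o(1)$. Hence, uniformly in $\xi$ and in the $f_i$,
\begin{equation}\label{flat}
\prod_i\widehat{f_i}(a_i'\xi)=\widehat{F^\flat}(\xi)+o(1).
\end{equation}

Next, \eqref{nu} with all coefficients equal to $1$ gives $\widehat\nu^{\,m}=\widehat{1_{[X]}}^{\,m}+o(1)$ uniformly, and likewise for $m+1$. Two complex numbers with equal $m$th powers and equal $(m+1)$st powers are equal. By compactness,
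\begin{equation}\label{unif}
\|\widehat\nu-\widehat{1_{[X]}}\|_\infty=o(1).
\end{equation}

\subsection*{Bounded models}
In case (i), let $A_1,\dots,A_k$ be the colour classes. In case (ii), let $k=1$ and let $A_1$ be the given set. Fix a large integer $d$, then a small $\eps>0$, and let $X$ be large. Partition $[X]$ into intervals $Y_1,\dots,Y_d$ of length $O(X/d)$, and put $f_{jl}=\nu1_{A_j\cap Y_l}$.

Let $S$ consist of $1$ and of all $\xi$ such that $|\widehat{f_{jl}}(\xi)|\ge\eps$ for some $j,l$. By \eqref{flat} and Parseval's identity, $|S|=O_{k,d,\eps}(1)$. By the pigeonhole principle, the Bohr set
\[
\{y:\|y\xi/q\|_{\R/\Z}\le\eps\text{ for all }\xi\in S\}
\]
has $\gg_{k,d,\eps}q$ elements. Let $\beta$ be its indicator function, normalised to have mean $1$, and put
\[
g_{jl}=f_{jl}*\beta*\beta,\qquad g_j=\sum_lg_{jl}.
\]
Since $\widehat\beta=1+O(\eps)$ on $S$, we have $\|\widehat{f_{jl}}-\widehat{g_{jl}}\|_\infty\ll\eps$. Since $\sum|\widehat\beta|^2=O_{k,d,\eps}(1)$, estimate \eqref{unif} gives, uniformly,
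\begin{equation}\label{model}
\nu*\beta*\beta=1_{[X]}*\beta*\beta+o(1).
\end{equation}
In particular $0\le g_j\le2$. Because $1\in S$, the function $g_{jl}$ is supported within $2\eps q$ of $Y_l$.

\subsection*{A one-sided counting lemma}
For all $j,l_1,\dots,l_s$ we claim that
\begin{equation}\label{count}
\mathcal T(f_{jl_1},\dots,f_{jl_s})\ge\mathcal T(g_{jl_1},\dots,g_{jl_s})-O(\eps).
\end{equation}
Split the first $s-1$ variables into two blocks of sizes greater than $\al$. Let $F_1,F_2$ be the functions \eqref{trunc} for these blocks. Let $G_1,G_2$ be their analogues formed from the $g_{jl_i}$. The $G_i$ are bounded by $2^s$, and $\|\widehat{F_i^\flat}-\widehat{G_i}\|_\infty\ll\eps$ by \eqref{flat}. By positivity, the left side of \eqref{count} is
\[
q^{-2}\sum_{y_1+y_2+a_sx=0}F_1(y_1)F_2(y_2)f_{jl_s}(x)\ge\sum_\xi\widehat{F_1^\flat}(\xi)\,\widehat{F_2^\flat}(\xi)\,\widehat{f_{jl_s}}(a_s\xi).
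\]
On the right, replace first $f_{jl_s}$ by $g_{jl_s}$, then $F_1^\flat$ by $G_1$, and then $F_2^\flat$ by $G_2$. At each step the other two factors are transforms of bounded functions. So each step costs $O(\eps)$, by Cauchy--Schwarz and Parseval. This proves \eqref{count}.

Sum \eqref{count} over the tuples $(l_i)$ with distinct entries. The omitted tuples contribute to $\mathcal T(g_j,\dots,g_j)$ only through solutions in which two variables are within $O((d^{-1}+\eps)q)$ of each other. As $s\ge3$, these are a proportion $O(d^{-1}+\eps)$ of all solutions modulo $q$. Hence the $\nu$-weighted number of solutions in $A_j$ with distinct entries, divided by $q^{s-1}$, is at least
\[
\mathcal T(g_j,\dots,g_j)-O(d^{-1}+d^s\eps).
\]
It remains to show that, for small $\eps$, some $\mathcal T(g_j,\dots,g_j)$ exceeds a positive constant independent of $d$ and $\eps$.

\subsection*{Conclusion}
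(i) Here $\sum_jg_j=\nu*\beta*\beta$. By \eqref{model}, this is at least $1/2$ at all but $O(\eps q)$ points of $[X]$. Colour $x\in[X]$ by an index $j$ maximising $g_j(x)$. There are $\gg_kX^{s-1}$ monochromatic solutions. Only $O(\eps X^{s-1})$ of them involve an exceptional point, and each of the others has weight at least $(2k)^{-s}$. So $\max_j\mathcal T(g_j,\dots,g_j)\gg_k1$.

(ii) Let $X$ run through a sequence along which $A_1$ has relative density bounded below. Discard the elements below a sufficiently small multiple of $X$. The non-zero values of $\nu$ on the rest are comparable, so $\E g_1=\E\nu1_{A_1}\gg_{A_1}1$. As $g_1\le2$, we have $g_1\gg_{A_1}1$ on $\gg_{A_1}q$ residues. View these residues as a subset of $[q]$ and apply the second theorem of Frankl, Graham and R\"odl. This gives $\mathcal T(g_1,\dots,g_1)\gg_{A_1}1$. \qed

\medskip
Theorems \ref{T2} and \ref{T3} as stated are the case $w=1$. With the prime weight, the same proofs give them for the set $\{\fl{p^\al}:p\text{ prime}\}$, with the count in Theorem \ref{T2}(ii) divided by $(\log X)^s$.

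\end{document}
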